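\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\les{\lesssim}
\def\eps{\varepsilon}
\def\calL{\mathcal{L}}
\def\calO{\mathcal{O}}
\def\calT{\mathcal{T}}
\def\calV{\mathcal{V}}
\def\tphi{\tilde\varphi}
\def\tpsi{\tilde\psi}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\jap}[1]{\langle #1\rangle}

\title{The cubic NLS on the line with a bounded potential\\ and a constant field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behavior of all Schwartz solutions of the cubic NLS on the line with a nonzero constant field and an arbitrary smooth bounded potential. The potential need not decay and the data need not be small. Defocusing solutions decay like $t^{-1/2}$ and exhibit modified scattering. Focusing solutions resolve into reflectionless waves in free fall. The proof combines a rigidity theorem with a comparison to the integrable flow.
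\end{abstract}

\tableofcontents

\section{Introduction}

This paper describes the large solutions of
\begin{equation}\label{eq:main}
i\p_tu=Hu+N(u),\qquad H=-\p_x^2-Fx+V(x),\qquad N(u)=2\sigma|u|^2u,\quad\sigma=\pm1 .
\end{equation}
The field $F>0$ may be arbitrarily weak. The potential $V$ is any real function that is bounded together with all its derivatives. It can be periodic, quasi-periodic, a sample of a random potential, or a well with many bound states. Schwartz data lead to global Schwartz solutions, which we observe in the falling frame
\begin{equation}\label{eq:frame}
u(t,x)=e^{i(Ftx-F^2t^3/3)}\,v(t,y),\qquad y=x-Ft^2 .
\end{equation}

\begin{thm}\label{thm:main}
Let $u$ solve \eqref{eq:main} with Schwartz data of any size.
\begin{enumerate}
\item[(a)] For every $s$ one has $\sup_{t\ge0}\|v(t)\|_{H^s}<\infty$.
\item[(b)] Let $\sigma=1$. Then $\|u(t)\|_{L^\infty}\les t^{-1/2}$, and there are $u_\infty\in L^2\cap L^\infty$ and $\delta>0$ such that as $t\to\infty$
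\[
v(t,y)=t^{-\frac12}\exp\Big(i\theta+\frac{iY^2}{4t}-2i\big|u_\infty(\tfrac Yt)\big|^2\log t\Big)u_\infty(\tfrac Yt)+R(t,y),
\]
with $\|R\|_{L^\infty}\les t^{-\frac12-\delta}$ and $\|R\|_{L^2}\les t^{-\frac\delta2}$. The real functions $\theta(t,y)$ and $Y(t,y)$ depend only on $V$ and $F$, and are given in \eqref{eq:thetaY}.
\item[(c)] Let $\sigma=-1$. Then $v(t)$ splits into widely separated reflectionless profiles and an error that is small in $L^\infty$. The eigenvalues of the profiles are the zeros of a limiting scattering coefficient $a_\infty$. If $a_\infty$ has no real zero, the profiles are finitely many multi-solitons. If in addition its zeros $\xi_j+i\eta_j$ are simple and the $\xi_j$ are distinct, then
\begin{equation}\label{eq:sol}
\Big\|v(t,y)-\sum_j2\eta_j\,e^{i(\vartheta_j(t)-2\xi_jy)}\operatorname{sech}\big(2\eta_j(y-y_j(t))\big)\Big\|_{L^\infty_y}\to0
\end{equation}
for suitable real $\vartheta_j(t)$ and $y_j(t)$, with $y_j(t)/t\to-4\xi_j$.
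\end{enumerate}
\end{thm}

Theorems~\ref{thm:def} and~\ref{thm:foc} give the detailed forms of (b) and (c).

Our starting point is the paper of Krieger, Schlag and Widmayer~\cite{KSW}. They prove modified scattering for $F=0$, $V=2/(1+x^2)$ and small data. Their result belongs to a line of work that began with the free equation~\cite{Oz,HN,IT} and has steadily lowered the decay required of the potential~\cite{GPR,CP,St}. It leaves two questions: how little decay is needed, and what large solutions do. Theorem~\ref{thm:main} shows that in a field both restrictions disappear. The field is essential, since for $F=0$ part (b) fails whenever $V$ supports a nonlinear bound state. In particular, our theorem does not contain that of~\cite{KSW}. In (c) we estimate the radiation only in $L^\infty$, and we do not prove that the conditions on $a_\infty$ are generic.

Large-data asymptotics are known for the integrable equation, by Deift--Zhou~\cite{DZ2} and Borghese--Jenkins--McLaughlin~\cite{BJM}, the latter under spectral conditions like those in (c). They extend to small perturbations of the defocusing equation~\cite{DZ1,CLT} and to an integrable problem with a delta potential and even data~\cite{DP}. Kawamoto and Mizutani~\cite{KM} treat large final states. For periodic potentials, small-data scattering is known for high powers~\cite{CV}. We know of no earlier asymptotic result for the cubic equation with a general non-decaying potential, even for small data.

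If $V=0$, the transformation \eqref{eq:frame} of Avron and Herbst~\cite{AH} removes the field, also for the nonlinear equation~\cite{CN}. For general $V$, Bentosela et al.~\cite{BCD} proved that $H$ has purely absolutely continuous spectrum. This does not settle the nonlinear problem, because a large solution creates its own potential well. Localized nonlinear states do occur in the lattice model~\cite{HS} and when the field is cut off at infinity~\cite{Sac}.

The paper is organized as follows. Section~\ref{sec:lin} contains linear estimates that are uniform in the energy. Section~\ref{sec:rigid} shows that no nonzero solution remains at bounded frequency. It follows the rigidity scheme of Martel--Merle~\cite{MM} and Kenig--Merle~\cite{KeM}, and ends with a decay argument of Froese--Herbst type~\cite{FH}. Section~\ref{sec:fall} turns this qualitative fact into a rate, by means of almost conservation laws as in~\cite{CKSTT}. In Section~\ref{sec:comp} a change of variables reduces \eqref{eq:main} to the integrable equation with an $O(t^{-2})$ error, which gives (a). The last two sections follow the scattering data of this forced equation and prove (b) and (c).

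We write $D=-i\p$, $\jap{f,g}=\int f\bar g$, and $\|\cdot\|$ for the $L^2$ norm in all variables present.

\section{The linear theory of $H$}\label{sec:lin}

Let $\calV$ be the set of real potentials with $\|V^{(j)}\|_\infty\le B_j$ for fixed constants $B_j$. It is translation invariant and compact in $C^\infty_{\rm loc}$. The constants in this section are uniform over $\calV$. The bound \eqref{eq:mourre} is a uniform version of the Mourre estimate of~\cite{BCD}.

\begin{lem}\label{lem:lin}
Let $E\in\R$, let $f$ be Schwartz, and set $g=(H-E)f$. For all $\lambda,\eps>0$, uniformly in $E$,
\begin{align}
|f(x)|&\le C_\lambda\int e^{-\lambda(x-x')_+}|g(x')|\,dx',\label{eq:kernel}\\
|\jap{V'f,f}|&\le\eps\|f\|^2+C_\eps\|g\|^2.\label{eq:mourre}
\end{align}
\end{lem}

\begin{proof}
After a translation, $E=0$. Fix $x_0\ge1$ with $Fx_0\ge2B_0+1$. For $x\ge x_0$ let $k=(Fx-V)^{1/2}$ and $e=k^{1/2}|f|+k^{-1/2}|f'|$. The substitution $f=k^{-1/2}h(S)$ with $S'=k$ gives
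\[
h_{SS}+h=O(k^{-4})h-k^{-3/2}g .
\]
Since $\int k^{-4}dS=\int k^{-3}dx<\infty$, Gr\"onwall's inequality yields
\begin{equation}\label{eq:LG}
e(x)\les e(x')+\Big|\int_x^{x'}k^{-1/2}|g|\Big|,\qquad x,x'\ge x_0 .
\end{equation}

Choose $x_\lambda<0$ so that $V-Fx\ge\lambda^2$ for $x\le x_\lambda$. Let $x'\to\infty$ in \eqref{eq:LG} and solve the ODE on $[x_\lambda,x_0]$. This gives $|f(x)|\le C_\lambda\int_x^\infty|g|$ for $x\ge x_\lambda$. For $x\le x_\lambda$, Kato's inequality gives $-|f|''+\lambda^2|f|\le|g|$. By the maximum principle,
\[
|f(x)|\le|f(x_\lambda)|+(2\lambda)^{-1}\int e^{-\lambda|x-x'|}|g(x')|\,dx' .
\]
This proves \eqref{eq:kernel}.

Pairing $g$ with $f/\jap x$ gives $\|\jap x^{-1/2}f'\|\les\|f\|+\|g\|$. Hence $\int_{x_0}^\infty e^2/k\les\|f\|^2+\|g\|^2$. Square \eqref{eq:LG} with $x=x_0$ and integrate it against $dx'/k(x')$ over $[x_0,R]$:
\[
e(x_0)^2\int_{x_0}^Rk^{-1}\les\|f\|^2+C_R\|g\|^2 .
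\]
The integral diverges as $R\to\infty$, so $e(x_0)\le\eps\|f\|+C_\eps\|g\|$ for every $\eps$. By the ODE, the same kind of bound holds for the $L^2$ norm of $f$ on any fixed bounded interval. Therefore
\begin{equation}\label{eq:loc}
\int\jap x^{-1}|f|^2\le\eps\|f\|^2+C_\eps\|g\|^2 .
\end{equation}
Finally, for real $p$, integration by parts gives
\[
2\Re\jap{g,pf'}-\Re\jap{g,p'f}=\int\big(\tfrac12p'''+2p'(Fx-V)+p(F-V')\big)|f|^2 .
\]
Take $p=xV/(F\jap x^2)$. The bracket equals $2V'+O(\jap x^{-1})$, and the left side is $O(\|g\|(\|f\|+\|g\|))$. Now \eqref{eq:loc} implies \eqref{eq:mourre}.
\end{proof}

Put $\calL=i\p_t-H$. By Plancherel's theorem in $t$, \eqref{eq:mourre} gives
\begin{equation}\label{eq:stM}
\Big|\iint V'|f|^2\Big|\le\eps\|f\|^2+C_\eps\|\calL f\|^2
\end{equation}
for Schwartz $f(t,x)$. By a spatial cutoff, this extends to smooth $f$ with $f,f_x,\calL f\in L^2$ and compact support in time. We also need the Carleman estimate
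\begin{equation}\label{eq:carl}
\sqrt{2\lambda F}\,\|e^{\lambda x}f\|\le\|e^{\lambda x}(\calL+V)f\|,\qquad\lambda>0,
\end{equation}
for Schwartz $f$ vanishing for large positive $x$. To see it, note that $e^{\lambda x}(\calL+V)e^{-\lambda x}$ has symmetric part $i\p_t+\p_x^2+\lambda^2+Fx$ and antisymmetric part $-2\lambda\p_x$. Their commutator is $2\lambda F$.

\section{Absence of trapped solutions}\label{sec:rigid}

\begin{thm}\label{thm:rigid}
If $U$ solves \eqref{eq:main} on $\R\times\R$ and $\sup_{t\in\R}\|U(t)\|_{H^s}<\infty$ for all $s$, then $U=0$.
\end{thm}

\begin{proof}
Fix constants $C_s$. Let $\mathcal K$ be the set of pairs $(V,U)$ such that $V\in\calV$ and $U$ is a solution with $\sup_t\|U(t)\|_{H^s}\le C_s$ for all $s$. This set is compact in $C^\infty_{\rm loc}$. It is invariant under time translations and under
\begin{equation}\label{eq:transl}
(V,U)\mapsto\big(V(\cdot+x_0),\,e^{-iFx_0t}U(t,\cdot+x_0)\big).
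\end{equation}
Suppose that it contains a pair with $U\ne0$.

With $\rho=|U|^2$ and $j=\Im(\bar UU_x)$ we have
\[
\rho_t+2j_x=0,\qquad j_t+\p_x\big(2|U_x|^2-\tfrac12\rho_{xx}+\sigma\rho^2\big)=(F-V')\rho .
\]
Let $0\le\chi(t,x)\le1$ be compactly supported in time, with derivatives of order at most three bounded by a fixed constant. Test the second law against $\chi^2$, and apply \eqref{eq:stM} to $f=\chi U$ with $\eps=F/4$. We find $\eps_0>0$ such that, whenever $|U|\le\eps_0$ on the support of $\chi$,
\begin{equation}\label{eq:key}
\iint\chi^2\rho\les\iint\Big(|\chi_t|+\sum_{l=1}^3|\p_x^l\chi|\Big)\big(|U|^2+|U_x|^2\big).
\end{equation}
Below, $\chi_0\in C_c^\infty(-1,1)$ is a fixed bump function.

\emph{Step 1: a minimal element.} Take $\chi=\chi_0((t-t_0)/T)$. If $|U|\le\eps_0$ for $|t-t_0|\le T$, then \eqref{eq:key} gives $\|U(t_0)\|^2\les1/T$. So a nonzero $U$ satisfies $\sup|U|>\eps_0$, and $\|U\|_\infty^2\le C_1\|U(t)\|$ bounds its mass from below. Hence there is a $T_0$ such that every nonzero $U$ in $\mathcal K$ exceeds $\eps_0$ somewhere in every time interval of length $T_0$. Recentering a minimizing sequence at such points, we obtain a nonzero element of minimal mass. We call it $U$ from now on.

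For each integer $n$ choose $\bar x(n)$ such that $|U(t,\bar x(n))|>\eps_0$ for some $t\in[n,n+T_0]$. Any limit of translates of $U$ by $(n,\bar x(n))$ is nonzero. By minimality it has the same mass as $U$, so the convergence is strong in $L^2$. It follows that $|\bar x(n+1)-\bar x(n)|\les1$. Interpolate $\bar x$ smoothly with bounded derivatives. Then
\[
\tau(R):=\sup_t\int_{|x-\bar x(t)|\ge R}\rho\,dx\to0\qquad(R\to\infty).
\]

\emph{Step 2: rapid decay.} For any $\nu>0$, interpolation with the $H^s$ bounds gives
\[
\|U(t)\|^2_{H^1(|x-\bar x|\ge R)}\les_\nu\tau(R)^{1-\nu}.
\]
In particular $|U|\le\eps_0$ in this region if $R$ is large. Let $\chi_1$ vanish on $[-1,1]$ and equal $1$ outside $[-2,2]$. Apply \eqref{eq:key} with
\[
\chi=\chi_0((t-t_0)/T)\,\chi_1((x-\bar x(t))/R),\qquad T=R^{1/2}.
\]
The time average of $\int\chi_1^2\rho\,dx$ is then $O(R^{-1/2}\tau(R)^{1-\nu})$. By the mass law, this integral varies by at most the same amount for $|t-t_0|\le T$. Thus
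\[
\tau(2R)\les_\nu R^{-1/2}\tau(R)^{1-\nu}.
\]
Iterating, with $\nu$ arbitrarily small, shows that $\tau$ decays faster than any power. So $U(t,\cdot+\bar x(t))$ is bounded in the Schwartz class. The energy $\int|U_x|^2+(V-Fx)\rho+\sigma\rho^2$ is therefore finite and conserved. This forces $\int x\rho$, and hence $\bar x$, to be bounded. Thus $U(t)$ itself is bounded in the Schwartz class.

\emph{Step 3: superexponential decay in the mean.} Let $f_T=T^{-1/2}\chi_0(t/T)U$ and $n_T(x)=\|f_T(\cdot,x)\|_{L^2_t}$. These functions are uniformly Lipschitz and uniformly rapidly decaying. Along a sequence $T\to\infty$ they converge uniformly to some $n$, and $n\ne0$ by conservation of mass. We have $\|\calL f_T(\cdot,x)\|_{L^2_t}\les\jap x^{-2}(n_T+T^{-1})$. Apply \eqref{eq:kernel} to the Fourier transform of $f_T$ in time. By Minkowski's inequality,
\[
n(x)\le C_\lambda\int e^{-\lambda(x-x')_+}\jap{x'}^{-2}n(x')\,dx' .
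\]
Multiply by $e^{\lambda\min(x,R)}$ and take the supremum. The contribution of large $x'$ can be absorbed on the left, uniformly in $R$. Hence $n(x)\les_\lambda e^{-\lambda x}$ for every $\lambda>0$.

\emph{Step 4.} Let $\chi_R(x)$ equal $1$ for $x\le R$ and $0$ for $x\ge R+1$. Apply \eqref{eq:carl} to $\chi_Rf_T$ and let $T\to\infty$. We estimate $\p_xf_T$ on $[R,R+1]$ by interpolation with the $H^2$ bound, and obtain
\[
\sqrt{2\lambda F}\,\|e^{\lambda x}\chi_Rn\|\le\big(B_0+2\|U\|_\infty^2\big)\|e^{\lambda x}\chi_Rn\|+Ce^{\lambda R}\|n\|_{L^2(R,R+1)}^{1/2}.
\]
Fix $\lambda$ large and let $R\to\infty$. By Step 3 we get $n=0$, a contradiction.
\end{proof}

\section{Estimates in the falling frame}\label{sec:fall}

The function $v$ of \eqref{eq:frame} solves
\begin{equation}\label{eq:v}
iv_t+v_{yy}=V_0v+N(v),\qquad V_0(t,y)=V(y+Ft^2).
\end{equation}
A frequency $\xi$ of $v$ corresponds to the frequency $\xi+Ft$ of $u$. We identify a symbol $m(\xi)$ with the multiplier $m(D)$, and write $V_0'=\p_yV_0$.

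\subsection{Almost conservation}

Let $\|f\|_X=\|f\|+\|(i\p_t+\p_y^2)f\|$. The Strichartz, local smoothing and bilinear estimates~\cite{Tao,OT} give
\begin{equation}\label{eq:X}
\|f\|_{L^\infty_tL^2_y}+\|f\|_{L^6}+\||D|^{1/2}f\|_{L^\infty_yL^2_t}\les\|f\|_X,\qquad\||D|^{1/2}(f\bar g)\|\les\|f\|_X\|g\|_X .
\end{equation}

A weight $\omega>0$ is \emph{moderate} if $\omega(\xi)\les\jap{\xi-\xi'}^n\omega(\xi')$ for some $n$. Let $W$ be bounded with all derivatives and let $\omega_1,\omega_2$ be moderate. Taylor's formula and the Calder\'on--Vaillancourt theorem give $\|\omega_1Wf\|\les\|\omega_1f\|$, as well as
\begin{equation}\label{eq:CV}
|\jap{[m,W]f,g}|\les\|\omega_1f\|\,\|\omega_2g\|\qquad\text{if }|m^{(j)}|\les_j\omega_1\omega_2\text{ for }j\ge1 .
\end{equation}
The same bound holds for $[m,W]+iW'm'$ if the hypothesis is assumed only for $j\ge2$.

We call $\omega$ \emph{admissible} if $\omega(\xi)=\Omega(|\xi-\xi_0|)$, where $\Omega>0$ is nondecreasing and $\Omega(2r+1)\les\Omega(r)$. Such a weight is moderate and satisfies $\omega(\xi_1-\xi_2+\xi_3)\les\sum\omega(\xi_j)$. Fix $T\ge1$ and set $\chi(t)=\chi_0((t-t_0)/T)$. The usual $L^2$ local theory in $X^{0,3/4}$, with the $L^6$ estimate, then gives
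\begin{equation}\label{eq:local}
\sup_{|t-t_0|\le T}\|\omega v(t)\|+\|\chi\omega v\|_X\les_T\inf_{|t-t_0|\le T}\|\omega v(t)\| .
\end{equation}
The constant depends only on $T$, the mass, $\calV$, and the doubling constant of $\Omega$. The same holds for any other smooth cutoff to this time window.

For real symbols $m(\xi)$ and $g(t,\xi)$ define
\[
M_m(t_0)=\int\chi^4\jap{mv,v}\,dt,\qquad B[g]=\Re\int\chi^4\jap{V_0'\,g(t,D)v,v}\,dt .
\]

\begin{lem}\label{lem:AC}
Let $\omega$ be admissible and $\eta>0$.
\begin{enumerate}
\item[(i)] If $|m^{(j)}|\les_j\eta\omega^2$ for $j\ge2$, then $|\p_{t_0}M_m+B[m']|\les_T\eta M_{\omega^2}$.
\item[(ii)] If $|h|+|\p_th|\les\eta\omega^2$ for $|t-t_0|\le T$, then $|B[(\xi+Ft)h]|\les_T\eta M_{\omega^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\p_{t_0}M_m=2\int\chi^4\,\Im\jap{V_0v+N(v),mv}\,dt$. By the second-order form of \eqref{eq:CV}, the potential contributes $-B[m']+O(\eta M_{\omega^2})$.

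After symmetrization, the nonlinearity contributes a quadrilinear form in $f=\chi v$. Its frequencies are $\xi_1=\xi$, $\xi_2=\xi+\alpha$, $\xi_3=\xi+\alpha+\beta$, $\xi_4=\xi+\beta$, and its symbol is a multiple of
\[
c=\sum_j(-1)^{j+1}m(\xi_j)=\alpha\beta\int_0^1\!\!\int_0^1m''(\xi+s\alpha+s'\beta)\,ds\,ds'.
\]
The two largest of the $\omega(\xi_j)$ are comparable, so $|c|\les\eta|\alpha\beta|\sum_{i\ne j}\omega(\xi_i)\omega(\xi_j)$. If $\tau_j$ are the time frequencies, then $2|\alpha\beta|\le\sum|\tau_j+\xi_j^2|$. We take absolute values on the Fourier side. We place the factor with the largest $|\tau_j+\xi_j^2|$ in $L^2$ and the other three in $L^6$. The result is $O(\eta\|\omega f\|_X^2\|f\|_X^2)$, and (i) follows from \eqref{eq:local}.

For (ii) use the identity
\[
2iV_0'(D+Ft)=[i\p_t+\p_y^2,V_0]-V_0'' .
\]
It gives $|\int\jap{V_0'(D+Ft)f,g}\,dt|\les\|\omega^{-1}f\|_X\|\omega g\|_X$. Take $f=\chi^2hv$ and $g=\chi^2v$.
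\end{proof}

For bounded $m$ and $\omega$, the lemma extends in integrated form to $L^2$ solutions, by approximation of the data.

\subsection{The low frequencies of $u$}

\begin{prop}\label{prop:low}
For every Schwartz function $\phi$ one has $\|\phi*u(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\end{prop}

\begin{proof}
Let $T=1$. Let $\chi_+$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $L$ set
\[
M^\pm(t_0,L)=M_m(t_0),\qquad m(\xi)=\chi_+\big(\pm(\xi+Ft_0)/L\big).
\]
In terms of $u$, these quantities are invariant under time translations and under \eqref{eq:transl}. Lemma~\ref{lem:AC} applies with $\eta=L^{-2}$, $h=m'/(\xi+Ft)$, and $\omega_L=\min(1,\jap{\xi+Ft_0}/L)^n$ for any $n$. Now let $L$ depend on $t_0$, with $dL/dt_0=\pm F/2$. Then $\pm\p_{t_0}m\ge0$, so for $s>0$
\begin{equation}\label{eq:mono}
M^\pm(t_0,L)\le M^\pm\big(t_0\pm s,L+\tfrac F2s\big)+C_n\int_L^\infty\sup_tM_{\omega_{L'}^2}(t)\,\frac{dL'}{L'^2}.
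\end{equation}
Taking $n=0$ shows that the last term may be replaced by $C/L$.

With the lower sign and $s=t_0$ we get $\limsup_{t\to\infty}M^-(t,L)\les1/L$. With the upper sign we get, for every fixed $L'$,
\[
\liminf_{t\to\infty}M^+(t,L')\ge M_\infty:=\lim_{L\to\infty}\limsup_{t\to\infty}M^+(t,L).
\]
Consequently
\begin{equation}\label{eq:tight}
\lim_{L\to\infty}\ \sup_{L'>L}\ \limsup_{t\to\infty}\big(M^-(t,L)+M^+(t,L)-M^+(t,L')\big)=0 .
\end{equation}

Take any $t_n\to\infty$ and $x_n\in\R$, and let $u_n(t,x)=e^{-iFx_nt}u(t_n+t,x_n+x)$. By \eqref{eq:X} and \eqref{eq:local}, a subsequence converges strongly in $L^3_{\rm loc}$, and weakly in $L^2$ at each time. The limit $U$ is an $L^2$ solution on $\R\times\R$, with a potential in $\calV$. Define $M^\pm$ for $U$, and set $\mu(L)=\sup_{t\in\R}(M^++M^-)(t,L)$. By \eqref{eq:tight} and weak lower semicontinuity, $\mu(L)\to0$.

Apply \eqref{eq:mono} to $U$ and let $s\to\infty$. If $\mu(L)\les L^{-d}$ and $2n>d$, then $M_{\omega_L^2}\les L^{-d}$, and we obtain $\mu(L)\les L^{-d-1}$. Starting from $d=0$, we see that $\mu$ decays faster than any power. By \eqref{eq:local}, $U$ is bounded in every $H^s$. Theorem~\ref{thm:rigid} gives $U=0$. Thus $u(t_n,x_n+\cdot)\rightharpoonup0$, which is the claim.
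\end{proof}

\subsection{A bound on the growth of Sobolev norms}

\begin{prop}\label{prop:crude}
For every integer $s\ge1$ one has $\|v(t)\|_{H^s}\les t^{2s/3}$ for $t\ge1$.
\end{prop}

\begin{proof}
Let $L=t_0^{3/5}$, $\omega=\jap{\xi/L}^s$, $m=\omega^2$ and $M(t_0)=M_m(t_0)$. By \eqref{eq:local} it suffices to show that $M\les t_0^{1/10}$. We choose parameters $\eps,T,K$ in this order, and then take $t_0$ large. The letter $C$ without subscript denotes constants independent of all four.

Since $|m'|\les L^{-1}m$, Lemma~\ref{lem:AC}(i) with $T=1$ shows that averages of $\|\omega v\|^2$ over unit windows change by a factor $1+O(L^{-1})$ per unit time. Together with \eqref{eq:local}, this gives
\begin{equation}\label{eq:flat}
\|\omega v(t)\|^2\le CT^{-1}M\qquad(|t-t_0|\le T).
\end{equation}
Since $m$ decreases with $L$, Lemma~\ref{lem:AC}(i) also gives $M'\le|B[m']|+C_TL^{-2}M$.

Let $\kappa(t,\xi)$ be a smooth cutoff to $|\xi+Ft|\le2K$, equal to $1$ for $|\xi+Ft|\le K$. We split $m'=m'(1-\kappa^2)+m'\kappa^2$. Because $|m'|\les\omega^2/(L+|\xi|)$, Lemma~\ref{lem:AC}(ii) applies to the first piece with $\eta=(Kt_0)^{-1}+(Lt_0)^{-1}$. On the support of $\kappa$ we have $\omega\simeq\omega_0:=\omega(Ft_0)$, and
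\[
m'(\xi)=m'(-Ft_0)+O_{K,T}(L^{-2}\omega^2),\qquad|m'(-Ft_0)|\le C\omega_0^2/t_0 .
\]
Set $f=\chi^2\omega_0\kappa v$, and commute one factor $\kappa$ through $V_0'$ by \eqref{eq:CV}. We obtain
\begin{equation}\label{eq:Mprime}
M'\le\frac C{t_0}\Big|\iint V_0'|f|^2\Big|+\frac{C_T}{Kt_0}M+C_{K,T}\,t_0^{-6/5}M .
\end{equation}

We apply \eqref{eq:stM} to $f$. In the falling frame $\calL=i\p_t+\p_y^2-V_0$, and
\[
\calL f=i(\chi^2)'\omega_0\kappa v+\chi^2\omega_0\big(i\kappa_tv+[\kappa,V_0]v\big)+\chi^2\omega_0\kappa N(v).
\]
By \eqref{eq:flat} and \eqref{eq:CV}, the first two terms have squared norm at most $C(T^{-2}+K^{-2})M$. We claim that the last one has squared norm $o(M)$ as $t_0\to\infty$.

Fix $L'\gg K+FT$. Write $v=v_l+v_h$, where $v_l$ is a smooth projection to $|\xi+Ft_0|\le2L'$ and $v_h$ has frequencies $|\xi+Ft_0|\ge L'$. Then
\[
v\bar vv=v_l\bar vv_l+v_h(\bar vv)+v_h(\bar vv_l).
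\]
After applying $\kappa$, the middle factor of the first term may be restricted to $|\xi+Ft_0|\les L'$. There it absorbs $\omega_0$. Moreover, $\|v_l\|_\infty\to0$ by Proposition~\ref{prop:low}. So this term is $o(M^{1/2})$.

In the other two terms, only frequencies of size at least $L'/2$ of the product in parentheses contribute. Split each of the three factors at $|\xi|=Ft_0/4$. The term in which all three lie below this threshold is annihilated by $\kappa$. In the remaining terms one factor absorbs $\omega_0$. By \eqref{eq:X} and \eqref{eq:local}, they are $O_T(L'^{-1/2}M^{1/2})$ in $L^2_tL^1_y$. Bernstein's inequality for $\kappa$ costs $K^{1/2}$. Since $L'$ is arbitrary, the claim follows.

Now \eqref{eq:Mprime} becomes
\[
M'\le\big(C\eps+C_\eps(T^{-2}+K^{-2})+C_TK^{-1}+o(1)\big)\frac M{t_0}.
\]
The parameters can be chosen so that the bracket is eventually less than $1/10$.
\end{proof}

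\section{Comparison with the integrable flow}\label{sec:comp}

\subsection{Removal of the potential}

Let $If(t,y)=\int_t^\infty f(s,y)\,ds$ and $\calT=\p_t-2Ft\p_y$. We write $f\in\calO^m$ if $|\calT^l\p_y^jf|\les t^{-m-l}$ for all $l,j\ge0$ and $t\ge1$. Then $\calO^m\calO^{m'}\subset\calO^{m+m'}$. Also $V_0\in\calO^0$, because $\calT V_0=0$.

\begin{lem}\label{lem:O}
If $f\in\calO^m$ with $m\ge0$, then $I\p_yf\in\calO^{m+1}$.
\end{lem}

\begin{proof}
Write $\p_yf=(\p_tf-\calT f)/(2Ft)$ and integrate by parts:
\[
I\p_yf=-\frac f{2Ft}+If_1,\qquad f_1=\frac f{2Ft^2}-\frac{\calT f}{2Ft}\in\calO^{m+2}.
\]
This gives the bounds with $l=0$. The others follow by induction on $l$, for all $m$ at once, from $\calT If_1=-f_1-2Ft\,I\p_yf_1$.
\end{proof}

Define $A=I\p_yV_0\in\calO^1$ and $\gamma=1+2I\p_yA\in1+\calO^2$. Set
\begin{equation}\label{eq:thetaY}
\theta=-\int_1^tV_0(s,0)\,ds+\int_0^yA(t,y')\,dy',\qquad Y=-2\int_1^tA(s,0)\,ds+\int_0^y\gamma(t,y')\,dy'.
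\end{equation}
Then $\theta_t=-V_0$, $\theta_y=A$, $Y_t=-2A$ and $Y_y=\gamma$. In particular $|Y-y|\les\log t+|y|t^{-2}$. From now on $t$ is so large that $\gamma\ge\frac12$. Define $w$ by
\begin{equation}\label{eq:w}
v(t,y)=e^{i\theta}\gamma^{1/2}\,w(t,Y(t,y)).
\end{equation}
The Sobolev norms of $v$ and $w$ are comparable. With $G=iA+\gamma_y/(2\gamma)$, equation \eqref{eq:v} becomes
\[
iw_t+\gamma^2w_{YY}+\big(2\gamma_y+2iA(\gamma-1)\big)w_Y+\Big(iA_y(1-\gamma^{-1})+G^2+\p_y\frac{\gamma_y}{2\gamma}\Big)w=\gamma N(w).
\]
That is,
\begin{equation}\label{eq:forced}
iw_t+w_{YY}-N(w)=P:=c_2w_{YY}+c_1w_Y+c_0w+(\gamma-1)N(w)+d_1w_Y+d_0w .
\end{equation}
Here $c_2=1-\gamma^2$, $c_1=-2\gamma_y$ and $c_0=A^2-\frac12\gamma_{yy}$ are real and belong to $\calO^2$. The $d_j$ and all their spatial derivatives are $O(t^{-3})$.

\begin{prop}\label{prop:Hs}
For all $j,k\ge0$,
\[
\|\jap{Y/t}^k\p_Y^jw\|\les1,\qquad\|\jap{Y/t}^k\p_Y^jP\|\les t^{-2}.
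\]
In particular $\|P\|_{L^1}\les t^{-3/2}$, and Theorem~\ref{thm:main}(a) holds.
\end{prop}

\begin{proof}
For every integer $s\ge1$ the equation with $P=0$ has a conserved energy $E_s(w)$, see~\cite{FT}. It equals $\|\p^sw\|^2$ plus integrals of monomials with $2+2l$ factors and $2s-2l$ derivatives, $1\le l\le s$. Put $\Lambda=1+\|w\|_{H^s}$. The mass is constant. By integration by parts and the Gagliardo--Nirenberg inequality, a monomial with $2+2l$ factors and $d\le2s$ derivatives integrates to $O(\Lambda^{(d+l)/s})$. Hence $E_s+C\simeq\Lambda^2$.

Only $P$ contributes to $E_s'$. Since $c_2$ is real, the quadratic terms are $O(t^{-2}\Lambda\|w\|_{H^{s+1}})$. The other terms have coefficients $O(t^{-2})$ and satisfy $d\le2s-2l+2$ with $l\ge1$. They are therefore $O(t^{-2}\Lambda^{2+1/s})$. Proposition~\ref{prop:crude} gives $\Lambda^{1/s}\les t^{2/3}$. It also gives $\|w\|_{H^{s+1}}\les t^{3/4}\Lambda$, by interpolation between $H^s$ and $H^{9s}$. Thus $|E_s'|\les t^{-5/4}(E_s+C)$, and all Sobolev norms are bounded.

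Next, \eqref{eq:v} and weighted interpolation give
\[
\frac d{dt}\|\jap y^kv\|^2\les\|\jap y^kv\|\,\|\jap y^{k-1}v_y\|\les\|\jap y^kv\|^{2-1/k}.
\]
So $\|\jap y^kv\|\les t^k$. Interpolating once more gives the same bound for all derivatives. The claims follow from \eqref{eq:w} and \eqref{eq:forced}.
\end{proof}

\subsection{Scattering data}

We recall the standard facts from~\cite{FT,DZ1}. For a Schwartz function $q$ consider
\begin{equation}\label{eq:ZS}
\Psi_Y=(-i\lambda\sigma_3+\mathbf Q)\Psi,\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\mathbf Q=\begin{pmatrix}0&q\\\sigma\bar q&0\end{pmatrix}.
\end{equation}
For $\Im\lambda\ge0$ the Jost solutions $\varphi=e^{-i\lambda Y}\tphi$ and $\psi=e^{i\lambda Y}\tpsi$ satisfy $\tphi\to e_1$ as $Y\to-\infty$ and $\tpsi\to e_2$ as $Y\to\infty$. The functions $\tphi$, $\tpsi$ and $a=\det(\varphi,\psi)$ are bounded and analytic in the upper half-plane. They equal $e_1$, $e_2$ and $1$ up to $O(1/\lambda)$. With $f^\#=(\bar f_2,\sigma\bar f_1)$, one has for real $\lambda$
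\begin{equation}\label{eq:S}
\tphi=a\tpsi^\#+be^{2i\lambda Y}\tpsi,\qquad\sigma\tpsi=a\tphi^\#-\bar be^{-2i\lambda Y}\tphi,\qquad|a|^2-\sigma|b|^2=1 .
\end{equation}
Put $b_0=be^{-4i\lambda^2t}$. The unforced flow preserves $a$ and $b_0$. If $iq_t+q_{YY}-N(q)=P$, variation of constants in \eqref{eq:ZS} gives
\begin{equation}\label{eq:var}
|\p_ta|,\ |\p_tb_0|\les\int|P|\,|\tphi|\,|\tpsi|\,dY .
\end{equation}
The bound on $a$ holds for $\Im\lambda\ge0$, and the bound on $b_0$ for real $\lambda$.

\section{Modified scattering}

In this section $\sigma=1$. Let $H^{1,1}=\{f:\ f,f',xf\in L^2\}$, and let $r=b/a$ be the reflection coefficient. We use three known results. Other normalizations of $r$ differ by a dilation, a sign, a conjugation or a factor $a/\bar a$, which does not affect the argument.

\begin{enumerate}
\item[(I)] The map $q\mapsto r$ is a bijection from $H^{1,1}$ onto $\{r\in H^{1,1}:\|r\|_\infty<1\}$, see~\cite{Zh}. Let $q[r]$ be the solution of $iq_t+q_{YY}=N(q)$ whose data have reflection coefficient $r$.
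\item[(II)] By \cite[Theorem 1.10]{DZ2}, for $0<\delta<\frac14$ and uniformly in $Y$,
\[
q[r](t,Y)=t^{-\frac12}e^{iY^2/4t-2i|\alpha(Y/t)|^2\log t}\alpha(Y/t)+O(t^{-\frac12-\delta}),
\]
where $|\alpha(\nu)|^2=-\frac1{4\pi}\log(1-|r(-\nu/4)|^2)$.
\item[(III)] Let $2<p<\infty$, $\|r_j\|_{H^{1,1}}\le\Lambda$ and $\|r_j\|_\infty\le\rho_0<1$. By \cite[(4.21)]{DZ1}, also quoted in~\cite{CLT},
\[
\|q[r_1](t)-q[r_2](t)\|_{L^\infty}\le C(p,\Lambda,\rho_0)\,t^{-\frac14-\frac1{2p}}\|r_1-r_2\|_{H^{1,1}},\qquad t\ge1 .
\]
\end{enumerate}

\begin{thm}\label{thm:def}
There are $r_\infty\in H^{1,1}$ with $\|r_\infty\|_\infty<1$ and $\delta>0$ such that
\[
\|w(t)-q[r_\infty](t)\|_{L^\infty}\les t^{-\frac12-\delta}.
\]
Theorem~\ref{thm:main}(b) holds with $u_\infty$ equal to the function $\alpha$ associated with $r_\infty$ in (II).
\end{thm}

We first improve the forcing term. We write $t^{o(1)}$ for a factor that is $O(t^\eps)$ for every $\eps>0$.

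\begin{lem}\label{lem:z}
There is a smooth function $z$, bounded in every $H^s$ and supported in $|Y|\le\ell(t)$ with $\ell(t)\le t^{1+o(1)}$ increasing, such that $\|z-w\|_{L^\infty}\les t^{-1}$ and
\[
\|iz_t+z_{YY}-N(z)\|_{L^1}\les t^{-\frac52+o(1)}.
\]
\end{lem}

\begin{proof}
Let $J=Y+2it\p_Y$ and $\mathcal E=\|Jw\|^2+4t^2\|w\|_{L^4}^4$. By Proposition~\ref{prop:Hs}, $\|JP\|\les t^{-1}$ and $\|P\|_{L^4}\les t^{-2}$. The pseudo-conformal identity gives
\[
\mathcal E'\le4t\|w\|_{L^4}^4+Ct^{-1}\|Jw\|+C\|w\|_{L^4}^3\le\mathcal E/t+Ct^{-1}\mathcal E^{1/2}+Ct^{-3/2}\mathcal E^{3/4}.
\]
Hence $\mathcal E\les t$, and $\|w\|_{L^3}^3\le\|w\|\,\|w\|_{L^4}^2\les t^{-1/2}$. By interpolation,
\begin{equation}\label{eq:L3}
\|\p^jw\|_{L^3}^3\les t^{-\frac12+o(1)}\qquad\text{for all }j .
\end{equation}

We remove the linear part of $P$ by modulating the symmetries of the equation. Let $Z=w_{YY}-N(w)$, and let $\beta_j=-Ic_j$, computed at fixed $y$. Then $\beta_j=O(t^{-1})$. By Lemma~\ref{lem:O}, $\beta_1$ and all spatial derivatives of the $\beta_j$ are $O(t^{-3})$. At fixed $Y$ we have $\p_t\beta_j=c_j+O(t^{-4})$. Put
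\[
h=i\beta_2Z+i\beta_1w_Y+i\beta_0w,\qquad\tilde w=w+h .
\]
The real-linear operator $\calL_w=i\p_t+\p_Y^2-N'(w)$ satisfies
\[
\calL_w(iw)=iP,\qquad\calL_w(iZ)=iP_{YY}-N'(w)(iP).
\]
Since the $\beta_j$ are real, it follows that
\[
\calL_wh=-c_2Z-c_1w_Y-c_0w+O\Big(t^{-3}\sum_{j\le4}|\p^jw|\Big).
\]
The part of $N(w+h)$ that is at least quadratic in $h$ is $O(|h|^2|w|+|h|^3)$. Comparing with \eqref{eq:forced}, we get
\[
|i\tilde w_t+\tilde w_{YY}-N(\tilde w)|\les t^{-3}\sum_{j\le4}|\p^jw|+t^{-2}\sum_{j\le2}|\p^jw|^3 .
\]
By Proposition~\ref{prop:Hs} and \eqref{eq:L3}, the $L^1$ norm of the right side is at most $t^{-5/2+o(1)}$.

For every $\eps>0$, cutting off $\tilde w$ smoothly at $|Y|\simeq t^{1+\eps}$ changes it and its equation by $O(t^{-n})$ for all $n$. Letting $\eps$ tend to zero slowly with $t$, we obtain $z$.
\end{proof}

From now on the scattering data are those of $z(t)$. On an interval $T\le t\le2T$ we write $\ell=\ell(2T)$. Then $a$, $b$ and $\tpsi(Y,\cdot)$, for $|Y|\le\ell$, are entire of exponential type at most $4\ell$.

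The next lemma estimates $a$ above the real axis and then returns to the axis. A similar step appears in~\cite{AC} for a boundary value problem.

\begin{lem}\label{lem:a}
The quantity $K(t)=\sup_{\lambda\in\R}|a(t,\lambda)|$ is bounded.
\end{lem}

\begin{proof}
The operator $\mathcal D=i\sigma_3(\p_Y-\mathbf Q)$ is self-adjoint. For $\Im\lambda=\eta\in(0,1]$, the quantity $|\tphi||\tpsi|/|a|$ is the norm of a one-sided diagonal value of the kernel of $R(\lambda)=(\mathcal D-\lambda)^{-1}$. Let $\lambda'=\Re\lambda+iC$ with $C$ large. Since $z$ is bounded, the kernel of $R(\lambda')$ is $O(e^{-|Y-Y'|})$. The identity
\[
R(\lambda)=R(\lambda')+(\lambda-\lambda')R(\lambda')^2+(\lambda-\lambda')^2R(\lambda')R(\lambda)R(\lambda')
\]
then gives $|\tphi||\tpsi|/|a|\les1/\eta$.

Take $\eta=T^{-5/4}$. By \eqref{eq:var} and Lemma~\ref{lem:z}, on the line $\Im\lambda=\eta$ the function $\log|a|$ changes by at most $T^{-1/4+o(1)}$ for $T\le t\le2T$. At time $T$ it is at most $\log K(T)$, by the maximum principle. By the Phragm\'en--Lindel\"of theorem, $K(t)\le e^{4\ell\eta}\sup_{\Im\lambda=\eta}|a(t,\lambda)|$. Therefore
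\[
\log K(t)\le\log K(T)+T^{-\frac14+o(1)}.
\]
Now sum over dyadic $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:def}]
By Lemma~\ref{lem:a} and \eqref{eq:S}, $|r|\le\rho_0<1$ and $|b|^2\les\log|a|^2$, uniformly in time. The trace formulas~\cite{FT} express $\int\lambda^{2s}\log|a|^2\,d\lambda$ as a multiple of $E_s(z)$. Hence $\|\jap\lambda^sb\|\les_s1$ for all $s$. By Bernstein's inequality,
\begin{equation}\label{eq:bern}
\|\p_\lambda^nb_0\|\les_nT^{n+o(1)},\qquad T\le t\le2T .
\end{equation}

We next gain a little integrability for the Jost solutions, as is done for orthogonal polynomials in~\cite{Den}. Let $\Pi_-$ be the projection onto the Hardy space of the lower half-plane. Divide the first relation in \eqref{eq:S} by $a$, which has no zeros in the upper half-plane, and apply $\Pi_-$:
\[
\tpsi^\#-e_1=-\Pi_-\big(re^{2i\lambda Y}\tpsi\big).
\]
The norm of $\Pi_-$ on $L^p(\R;\mathbb C^2)$ tends to $1$ as $p\to2$. Choose $p>2$ so that this norm is less than $1/\rho_0$, and write $2/p=1-4\delta$, where we may assume $\delta\le1/16$. Since $|\tpsi^\#-e_1|=|\tpsi-e_2|$, we obtain $\|\tpsi-e_2\|_{L^p_\lambda}\les1$. By Bernstein's inequality, $\|\tpsi-e_2\|_{L^4_\lambda}^2\les\ell^{1/2-4\delta}$ for $|Y|\le\ell$. Also $|\tphi|\les|\tpsi|$ by \eqref{eq:S}. Now \eqref{eq:var} and Lemma~\ref{lem:z} give
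\[
\|\p_tb_0\|_{L^2(|\lambda|\le T^{1/2})}\les T^{-2-4\delta+o(1)}.
\]
The range $|\lambda|>T^{1/2}$ is negligible by the weighted bounds on $b$. Hence
\[
\|b_0(t)-b_0(T)\|\les T^{-1-4\delta+o(1)}.
\]
Interpolate this with \eqref{eq:bern} for large $n$, and with the weighted bounds. We find that $b_0(t)$ converges in $H^{1,1}$ at the rate $t^{-2\delta}$.

On the real axis $\log|a|=\frac12\log(1+|b_0|^2)$, and $\arg a$ is its Hilbert transform. So $a-1$ converges in $H^1$ at the same rate. Thus $r_0(t)=b_0/a$ converges in $H^{1,1}$ at the rate $t^{-2\delta}$, to some $r_\infty$ with $|r_\infty|\le\rho_0$. By (I), $z(t)=q[r_0(t)](t)$. Applying (III) with exponent close to $2$, and using $\|z-w\|_\infty\les t^{-1}$, proves the first assertion.

The $L^\infty$ statements in Theorem~\ref{thm:main}(b) follow from (II) and \eqref{eq:w}. For the $L^2$ bound, use the $L^\infty$ bound on $|Y|\le t^{1+\delta}$. On the complement, use Proposition~\ref{prop:Hs} and $\jap\nu\alpha\in L^2$.
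\end{proof}

\section{Soliton resolution}\label{sec:foc}

In this section $\sigma=-1$, and the scattering data are those of $w(t)$. The matrix $\mathbf Q$ is now skew-Hermitian, so $|\tphi|,|\tpsi|\le1$ for $\Im\lambda\ge0$. By \eqref{eq:var} and Proposition~\ref{prop:Hs},
\begin{equation}\label{eq:ainf}
a(t)\to a_\infty\ \text{ uniformly on }\Im\lambda\ge0,\qquad b_0(t)\to b_\infty\ \text{ uniformly on }\R .
\end{equation}
Thus $a_\infty$ is analytic, continuous up to the boundary, bounded by $1$, and tends to $1$ at infinity.

For $Q\in H^1$ and $\Im\lambda>0$, the functions $\tphi_Q$, $\tpsi_Q$ and $a_Q$ are still defined and bounded by $1$. One has $a_Q=\det_2(1-R_0\mathbf Q)$ with $R_0=(\p_Y+i\lambda\sigma_3)^{-1}$, see~\cite{KVZ,KT}. The zeros of $a_Q$ are the \emph{eigenvalues} of $Q$. We call $Q$ \emph{reflectionless} if $|a_Q|=1$ a.e.\ on $\R$. If $a_Q$ is a finite Blaschke product, then $Q$ is a multi-soliton. Indeed, removing the eigenvalues by B\"acklund transformations~\cite{KT} leaves a potential with $a\equiv1$. That potential vanishes, because $a_Q(i\eta)=1-\|Q\|^2/(2\eta)+o(1/\eta)$.

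\begin{thm}\label{thm:foc}
Every sequence $t_n\to\infty$ has a subsequence along which
\[
v(t_n,y)=\sum_{j\le J}Q_j(y-y_n^j)+e_n^J(y),\qquad\lim_{J\to\infty}\limsup_{n\to\infty}\|e_n^J\|_{L^\infty}=0 .
\]
Here $|y_n^j-y_n^k|\to\infty$ for $j\ne k$, and each $Q_j\in\bigcap_sH^s$ is reflectionless, possibly zero. The eigenvalues of all the $Q_j$ together are exactly the zeros of $a_\infty$ in $\Im\lambda>0$, with multiplicity.

If $a_\infty$ has no real zero, then finitely many $Q_j$ are nonzero and each is a multi-soliton. If in addition the zeros are simple and have distinct real parts, then \eqref{eq:sol} holds.
\end{thm}

The main point is the following lemma, which is in the spirit of Remling's theorem on reflectionless limits~\cite{Rem}.

\begin{lem}\label{lem:refl}
Let $t_n\to\infty$ and $w(t_n,\cdot+Y_n)\rightharpoonup Q$. Then $Q$ is reflectionless. Along a subsequence, the functions $\tphi$ and $\tpsi$ of $w(t_n,\cdot+Y_n)$ converge to $c_-\tphi_Q$ and $c_+\tpsi_Q$. The factors $c_\pm(\lambda)$ are analytic and bounded by $1$, and $a_\infty=c_-c_+a_Q$.
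\end{lem}

\begin{proof}
By Montel's theorem and \eqref{eq:ZS}, these functions have limits $\tphi_*$ and $\tpsi_*$ along a subsequence. The convergence is locally uniform for $\Im\lambda>0$ and weak-$*$ on $\R$. The limits are bounded by $1$ and solve the equations with potential $Q$. Hence they are multiples of $\tphi_Q$ and $\tpsi_Q$. The factors are bounded by $1$, as one sees by letting $Y\to\mp\infty$. Taking determinants gives $a_\infty=c_-c_+a_Q$.

We may assume that $-Y_n/(4t_n)\to\lambda_0\in[-\infty,\infty]$. At the point $Y_n$, the first relation in \eqref{eq:S} reads
\[
\tphi=a\tpsi^\#+b_0e^{i\Theta_n}\tpsi,\qquad\Theta_n=4\lambda^2t_n+2\lambda Y_n .
\]
Let $h\in C_c^\infty(\lambda_0,\infty)$. On its support $\Theta_n'\ge ct_n$. Integration by parts shows that the Fourier transform of $(\lambda+i)he^{i\Theta_n}$ tends to zero in $L^2(-\infty,0)$. On the other hand, $\tpsi/(\lambda+i)$ is bounded in the Hardy space of the upper half-plane. Therefore $\int he^{i\Theta_n}\tpsi\,d\lambda\to0$.

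By \eqref{eq:ainf} and approximation, we conclude that $\tphi_*=a_\infty\tpsi_*^\#$ for a.e.\ $\lambda>\lambda_0$. In the same way, the second relation in \eqref{eq:S} gives $\tpsi_*=-a_\infty\tphi_*^\#$ for a.e.\ $\lambda<\lambda_0$. Since $f^\#\perp f$, and $c_\pm\ne0$ a.e., the vectors $\tphi_Q$ and $\tpsi_Q$ are orthogonal a.e.\ on $\R$.

They are also unit vectors a.e. Indeed, $|\tphi_Q|\le1$ is independent of $Y$ for real $\lambda$. Its Poisson integral at $\lambda=i$ is at least $|\tphi_Q(Y,i)|$, which tends to $1$ as $Y\to-\infty$. The same argument applies to $\tpsi_Q$. Hence $|a_Q|=1$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:foc}]
It suffices to prove the statements for $w$. Indeed, $\theta_y\to0$ and $\gamma\to1$ uniformly, so \eqref{eq:w} only moves the profiles and multiplies them by constant phases. The profile decomposition~\cite{Ger} of the bounded sequence $w(t_n)$ in $H^1$ gives the stated form, with centers $Y_n^j$. The profiles are reflectionless by Lemma~\ref{lem:refl}.

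\emph{The eigenvalues.} Let $\mathbf Q_1$ come from one translated profile, and $\mathbf Q_2$ from a sequence that is bounded in $H^1$ and tends to zero locally around that profile. The operators $K_j=-R_0\mathbf Q_j$ are bounded in the Hilbert--Schmidt norm. The kernel of $R_0$ decays exponentially. Approximating the profile by a compactly supported function, we see that $K_1K_2\to0$ in trace norm. The identity
\[
{\det}_2\big((1+K_1)(1+K_2)\big)={\det}_2(1+K_1)\,{\det}_2(1+K_2)\,e^{-\operatorname{tr}K_1K_2}
\]
then shows, by induction on $J$, that
\[
a(t_n)=a_{e_n^J}\prod_{j\le J}a_{Q_j}+o(1)
\]
locally uniformly in $\Im\lambda>0$. Since $\|R_0\|_{L^2\to L^2}\le1/\Im\lambda$, the function $a_{e_n^J}$ has no zeros with $\Im\lambda>\|e_n^J\|_\infty$. The statement on the eigenvalues follows from Hurwitz's theorem on letting $J\to\infty$.

If $a_\infty$ has no real zero, its inner factor is a finite Blaschke product. By Lemma~\ref{lem:refl} each $a_{Q_j}$ divides it. So each $Q_j$ is a multi-soliton, and each nonzero one accounts for at least one zero of $a_\infty$.

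\emph{Simple zeros.} Let $\lambda_*$ be a simple zero of $a_\infty$. For large $t$, the function $a(t)$ has a simple zero $\lambda(t)=\xi(t)+i\eta(t)\to\lambda_*$, and $|\lambda'|\les t^{-3/2}$ by \eqref{eq:var}. At this zero $\varphi=\beta(t)\psi$. Define $Y_*(t)=\log|\beta|/(2\eta)$, so that
\begin{equation}\label{eq:center}
|\tphi|=e^{2\eta(Y_*-Y)}|\tpsi|\qquad\text{at }\lambda=\lambda(t).
\end{equation}
Along any sequence of times, consider the profile $Q_j$ that has the eigenvalue $\lambda_*$. Since the zero is simple, Lemma~\ref{lem:refl} gives $c_\pm(\lambda_*)\ne0$ for this profile. By \eqref{eq:center}, $Y_n^j-Y_*(t_n)$ is bounded, and $|\tphi|=|\tpsi|$ is bounded below at $Y=Y_*(t_n)$. As the sequence was arbitrary, the lower bound holds for all large $t$.

For the unforced flow, the time part of the Lax pair gives $\p_t\beta=4i\lambda^2\beta$. The forcing changes $\p_t\tphi$ and $\p_t\tpsi$ by $O(\|P\|_{L^1})$, since the propagators of the normalized equations are contractions. The motion of $\lambda(t)$ contributes $O(|\lambda'|)$, by Cauchy's estimate. Differentiate \eqref{eq:center} in $t$ at fixed $Y$, and then set $Y=Y_*$. Using the lower bound, we get
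\[
Y_*'=-4\xi(t)+O(t^{-3/2}).
\]
Thus the profile carrying $\lambda_*$ is located at $(-4\Re\lambda_*+o(1))t$. If the zeros have distinct real parts, no profile can carry two of them. Each nonzero profile is then a single soliton, and \eqref{eq:sol} follows.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\end{document}
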